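\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Sp{\mathbb S}
\def\Dom{\mathcal D}
\def\Re{{\rm Re}}
\def\Im{{\rm Im}}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\d{{\rm d}}
\def\one{\mathbf 1}
\def\cF{\mathscr F}
\def\cS{\mathscr S}
\def\Sob{\mathscr H}
\def\cA{\mathcal A}
\def\cQ{\mathcal Q}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\tr{{\scriptscriptstyle\#}}
\def\slim{\mathop{\text{\rm s-lim}}}

\begin{document}

\title{On many-body Schr\"odinger operators with complex inverse square potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the operators
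\[
-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}\frac{g_{ij}}{|x_i-x_j|^2},
\]
and more general many-body Schr\"odinger operators whose interactions are homogeneous of degree $-2$. The number of particles, the dimension and the complex coupling constants are arbitrary. We prove a dichotomy. Either the spectrum is the whole complex plane, or the M{\o}ller operators exist, are invertible, and make the operator similar to the free Laplacian. The first alternative holds exactly when some cluster falls to the center. This never happens if all $g_{ij}$ lie in the open upper half-plane, however large they are.

The same method applies to the Calogero--Moser operators of any finite reflection group, for all complex multiplicities with a locally integrable weight. It shows that the Dunkl transformation with a complex multiplicity is bounded and invertible on $L^2$. Finally, we prove that this holomorphic family cannot be continued across any point of the boundary of its region of parameters. On the half-line this answers a question of Bruneau, Derezi\'nski and Georgescu.
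\end{abstract}

\tableofcontents

\section{Introduction}

The expression
\begin{equation}\label{Lm}
L_m:=-\partial_r^2+\Big(m^2-\frac14\Big)\frac1{r^2},
\end{equation}
with the boundary condition $r^{1/2+m}$ at $0$, defines a holomorphic family of closed operators $H_m$ on $L^2(\R_+)$ for $\Re(m)>-1$, see \cite{BDG}. Derezi\'nski and Richard \cite{DR} showed that these operators behave as if they were self-adjoint. For every such $m$, the Hankel transformation is bounded and diagonalizes $H_m$, and the M{\o}ller operators exist and are invertible. Their proof uses exact formulas. It leaves open whether the phenomenon belongs to one solvable model or is a general consequence of homogeneity.

We show that it is general. Consider
\begin{equation}\label{Nbody}
H=-\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}\frac{g_{ij}}{|x_i-x_j|^2}
\quad\hbox{on }L^2(\R^{dN}),\qquad g_{ij}\in\C .
\end{equation}
Our framework also allows different masses, anisotropic potentials and many-body forces. Such operators are in general not solvable. We say that a cluster \emph{collapses} if its angular operator has an eigenvalue in $]-\infty,0]$. For \eqref{Lm} this means $m^2\leq0$. Theorem \ref{main} states that collapse is the only obstruction. If some cluster collapses, then the spectrum of $H$, defined by its natural form, is $\C$. Otherwise the limits
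\[
W^\pm=\slim_{t\to\pm\infty}\e^{\i tH}\e^{\i t\Delta}
\]
exist, are bounded and invertible, and $H=W^\pm(-\Delta)(W^\pm)^{-1}$. Thus asymptotic completeness holds, with no smallness assumption. If all $g_{ij}$ are equal to $g$, this happens precisely for $g\in\C\setminus]-\infty,-g_*]$, where $g_*$ is the many-particle Hardy constant.

The form realization corresponds to $\Re(m)>0$. For the Calogero--Moser operators $H(k)$ of a finite reflection group we reach the full analog of the region $\Re(m)>-1$. It consists of the complex multiplicities $k$ for which the Dunkl weight is locally integrable. For $N$ particles on a line it is the half-plane $\Re(k)>-1/N$. Theorem \ref{CM} gives similarity and asymptotic completeness in this whole region. It also shows that the Dunkl transformation is an isomorphism of the weighted $L^2$ space for complex $k$.

One would like to know whether these regions are maximal. For $H_m$ the question was raised in \cite{BDG}, and it is listed as open in \cite{DR} and \cite{DG}. Theorem \ref{boundary} shows that neither $H_m$ nor $H(k)$ extends across any boundary point, even as a continuous family of closed operators.

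Let us describe the method. In polar coordinates $H$ has the form \eqref{Lm}, with $m^2$ replaced by an operator $\Lambda$ on the unit sphere. We would like to substitute $M=\sqrt\Lambda$ for the order of the Hankel transformation. But $\Lambda$ is not self-adjoint, and its potential is as singular as that of $H$, so it is not a lower order perturbation of a self-adjoint operator. The main observation is that the substitution is possible as soon as the \emph{wave equation} for $\Lambda$ is well posed. Unlike similarity to a self-adjoint operator, this property is local and survives arbitrary bounded perturbations. Near a given point of the sphere, $\Lambda$ differs by a bounded potential from an operator built out of a system of lower dimension. This allows an induction on the dimension, in which the size of the coupling plays no role. The one-dimensional input is a bound on Gegenbauer expansions which is uniform in the complex order.

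Let us now compare our results with the literature. For real potentials, $N$-body asymptotic completeness is due to Sigal and Soffer \cite{SS}, see also Graf \cite{Gr} and, for long-range potentials, Derezi\'nski \cite{De}. For complex potentials the basic tool is Kato's theory of smooth perturbations \cite{K1}, which requires small coupling. It was adapted to $N$ particles by Iorio and O'Carroll \cite{IO}. Results for large complex potentials, such as \cite{FF,Fr,St}, concern relatively compact perturbations, and there completeness depends on the absence of spectral singularities. We do not know of an earlier completeness theorem for a non-integrable many-body system with large complex interactions.

The inversion theorem for the Dunkl transformation was proved by de Jeu \cite{dJ1} for $\Re(k)\geq0$. The Plancherel theorem of \cite{Du,dJ1} requires $k\geq0$, see \cite[Thm.~2.2]{dJ2}. For non-real $k$ the transformation fails to be isometric already in rank one, where its boundedness follows from \cite{BDG,DR}. Langen \cite{La} has recently obtained pointwise bounds on the Dunkl kernel for $\Re(k)\geq0$. Their constants depend on a regular spectral parameter, and we do not use them.

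Several ingredients are known. In the self-adjoint case, separation of variables with an operator as the order is classical \cite{CT}, and so is the resulting form of the scattering operator \cite{MZ}. For the real Calogero model the scattering operator goes back to \cite{Ca}. We use Fattorini's theorem on cosine functions \cite{ABHN}, Haase's decomposition of group generators \cite{Ha}, and a variant of the functional calculus of \cite{BdL,Ha}. The Toeplitz--Hankel structure of connection coefficients, used in Appendix \ref{app}, was exploited for numerical purposes in \cite{TWO}.

All our operators are exactly homogeneous. We do not treat many-body analogs of the boundary conditions of \cite{DR} which break the homogeneity.

\section{Many-body inverse square potentials}

\subsection{Notation}\label{notation}

On $L^2$ spaces we use the scalar product $(f|g)$ and the bilinear form $\langle f|g\rangle:=\int fg$. The transpose of $A$ with respect to the latter is $A^\tr$. We call $A$ \emph{symmetric} if $\langle Af|g\rangle=\langle f|Ag\rangle$ on its domain $\Dom(A)$. Note that a symmetric operator which is onto is also injective. The spectrum $\sigma(A)$ is the set of $z$ for which $A-z$ does not have a bounded, everywhere defined inverse. Sobolev spaces are denoted by $\Sob^j$ and $\Sob^j_0$. The letter $c$ denotes positive constants.

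Let $X$ be a Euclidean space of dimension $n$. The unit sphere of a subspace $Y$ is $\Sp_Y$, and $\Sp:=\Sp_X$. In dimension $1$ it consists of two points. We use the identification
\begin{equation}\label{polar}
L^2(X)\simeq L^2(\R_+)\otimes L^2(\Sp),\qquad
r^{\frac{1-n}2}g(r)\phi(x/r)\leftrightarrow g\otimes\phi,\quad r=|x|.
\end{equation}
If $n\geq2$ and $\omega\in\Sp$, we write points of $\Sp$ as $\cos(\theta)\,\omega+\sin(\theta)\,\omega'$ with $\omega'\in\Sp_{\omega^\perp}$. Then
\begin{equation}\label{susp}
L^2(\Sp)\simeq L^2(]0,\pi[)\otimes L^2(\Sp_{\omega^\perp}),\qquad
(\sin\theta)^{\frac{2-n}2}g(\theta)\phi(\omega')\leftrightarrow g\otimes\phi .
\end{equation}
The cap $\{\theta<\epsilon\}$ is denoted by $O(\omega,\epsilon)$. Finally, a \emph{half-strip} is a set
\[
\Pi(\beta,b):=\{m\in\C\mid \Re(m)\geq\beta,\ |\Im(m)|\leq b\}.
\]

\subsection{The operator and its angular parts}

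Let $\{X^a\}_{a\in\cA}$ be a finite nonempty family of nonzero subspaces of $X$, and let $x^a$ be the orthogonal projection of $x$ onto $X^a$. Let $V_a$ be a measurable complex function on $X^a$, homogeneous of degree $-2$ and bounded on $\Sp_{X^a}$. For a subspace $Y\subset X$ we set
\[
\cA_Y:=\{a\mid X^a\subset Y\},\qquad
V_Y(x):=\sum_{a\in\cA_Y}V_a(x^a),\qquad
\rho_Y(x):=\sum_{a\in\cA_Y}|x^a|^{-2}.
\]
We drop the subscript when $Y=X$. In \eqref{Nbody}, the index $a$ is a pair of particles and $X^a$ is the space of their relative positions.

Consider the Hilbert space and the bounded symmetric bilinear form
\[
\cQ:=\{u\in\Sob^1(X)\mid\rho^{1/2}u\in L^2\},\qquad
h(v,u):=\int_X(\nabla v\cdot\nabla u+Vvu).
\]
We define $H$ as the \emph{operator of the form} $h$. This means that $u\in\Dom(H)$ and $Hu=f\in L^2$ if $u\in\cQ$ and $h(v,u)=\langle v|f\rangle$ for all $v\in\cQ$. We do not assume that $h$ is sectorial. If all $X^a$ have dimension at least $3$, then $\cQ=\Sob^1(X)$ by Hardy's inequality.

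Similarly, the \emph{angular operator} $\Lambda_Y$ on $L^2(\Sp_Y)$ is the operator of the form
\[
\ell_Y(v,u):=\int_{\Sp_Y}\Big(\nabla v\cdot\nabla u+\big(V_Y+\tfrac14(\dim Y-2)^2\big)vu\Big)
\]
on $\cQ(\Sp_Y):=\{u\in\Sob^1(\Sp_Y)\mid\rho_Y^{1/2}u\in L^2\}$.

A \emph{cluster subspace} is a sum of one or more of the $X^a$. We call $V$ \emph{collapsing} if, for some cluster subspace $Y$, the operator $\Lambda_Y$ has an eigenvalue in $]-\infty,0]$. An eigenvalue $-\tau^2$ corresponds to zero energy solutions of the subsystem which are homogeneous of degree $1-\frac12\dim Y\pm\i\tau$.

\subsection{The dichotomy}

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] If $V$ is collapsing, then $\sigma(H)=\C$.
\item[(ii)] If $V$ is not collapsing, then $\i H$ generates a bounded group. The M{\o}ller operators
\[
W^\pm:=\slim_{t\to\pm\infty}\e^{\i tH}\e^{\i t\Delta}
\]
exist and are bounded invertible operators on $L^2(X)$. They satisfy
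\[
H=W^\pm(-\Delta)(W^\pm)^{-1},\qquad \Dom(\sqrt H)=W^\pm\Sob^1(X)=\cQ .
\]
\end{enumerate}
\end{theorem}

Formulas for $W^\pm$ and for the scattering operator are given in Section \ref{scatt}. We first apply the theorem to \eqref{Nbody}. Let $g_*\geq0$ be the largest constant such that
\[
\int|\nabla u|^2\geq g_*\sum_{i<j}\int\frac{|u|^2}{|x_i-x_j|^2},\qquad u\in\cQ .
\]
Inequalities of this type are studied in \cite{HHLT}.

\begin{corollary}
Let $N\geq2$ and $d\geq1$, and let $H$ be given by \eqref{Nbody}.
\begin{enumerate}
\item[(i)] The conclusions of Theorem \ref{main}(ii) hold if all $\Im(g_{ij})$ are positive, or if all are negative.
\item[(ii)] If all $g_{ij}$ are equal to $g$, they hold if and only if $g\notin]-\infty,-g_*]$.
\end{enumerate}
\end{corollary}

\begin{proof}
An eigenfunction $\phi$ of $\Lambda_Y$ with a real eigenvalue satisfies $\int\Im(V_Y)|\phi|^2=0$. This proves (i), and (ii) for non-real $g$. If $g>-g_*$, then $h(\bar u,u)+\|u\|^2$ is coercive on $\cQ$. Hence $-1\notin\sigma(H)$, and $V$ is not collapsing. Conversely, let $g$ be real and let the conclusions hold. Then $H$ is self-adjoint and nonnegative, and $\Dom(\sqrt H)=\cQ$. Therefore $h(\bar u,u)+\|u\|^2\geq c\|\rho^{1/2}u\|^2$ on $\cQ$. Scaling removes the term $\|u\|^2$, so that $g>-g_*$.
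\end{proof}

\subsection{The collapsing case}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $Y$ be a cluster subspace and $\Lambda_Y\phi=m^2\phi$, with $m\in\i\R$ and $\phi\neq0$. Write $x=(y,z)\in Y\oplus Y^\perp$ and $r=|y|$. Suppose that $\sigma(H)\neq\C$. The resolvent set is open, so $G:=(H+\kappa^2)^{-1}$ exists for some $\kappa$ with $\Re(\kappa)>0$. By the closed graph theorem $G$ is bounded from $L^2$ to $\cQ$. Since $\rho\geq r^{-2}$, the operator $r^{-1}G$ is bounded. The identity $\langle f|u\rangle=\langle Gf|(H+\kappa^2)u\rangle$ then gives
\begin{equation}\label{apriori}
\|u\|\leq c\|r(H+\kappa^2)u\|,\qquad u\in\Dom(H).
\end{equation}

If $a\notin\cA_Y$, then $z\mapsto z^a$ does not vanish identically on $Y^\perp$. Choose $\zeta\in C_{\rm c}^\infty(Y^\perp)$ of norm $1$, supported where all these $z^a$ are nonzero. Let $\zeta_s$ be $\zeta(\cdot/s)$, normalized in $L^2$. (If $Y=X$, this factor is omitted.) Apply \eqref{apriori} to $u=g\otimes\phi\otimes\zeta_s$ with $g\in C_{\rm c}^\infty(\R_+)$. The contributions of $\Delta_z$ and $V-V_Y$ are $O(s^{-2})$. Letting $s\to\infty$ we obtain
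\begin{equation}\label{apriori1}
\|g\|\leq c\|r(L_m+\kappa^2)g\|,\qquad g\in C_{\rm c}^\infty(\R_+).
\end{equation}

Let $w(t):=K_m(\kappa\e^t)$, where $K_m$ is the MacDonald function. Since $m\in\i\R$, we have $|w'(t)|\leq c$ and $|w(t)|\leq c(1+|t|)$. Take $\eta\in C_{\rm c}^\infty(\R)$ equal to $1$ near $0$, and set $g_T(r):=\sqrt r\,K_m(\kappa r)\,\eta(T^{-1}\ln r)$. Then
\[
\|r(L_m+\kappa^2)g_T\|^2=\int_\R\Big|\frac2T\eta'\Big(\frac tT\Big)w'(t)+\frac1{T^2}\eta''\Big(\frac tT\Big)w(t)\Big|^2\d t=O(T^{-1}).
\]
But $\|g_T\|$ has a positive limit as $T\to\infty$. This contradicts \eqref{apriori1}.
\end{proof}

\section{Bessel and Gegenbauer operators}

In this section we give one-dimensional estimates which are uniform on half-strips. We then replace the order $m$ by an operator.

\subsection{Hankel transformation}

For $\Re(m)>-1$ let $\cF_m$ be the operator with the kernel $\sqrt{rr'}J_m(rr')$. We recall from \cite[Sec.~4.3]{DR} that
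\begin{equation}\label{hankel}
\cF_m=\cF_m^\tr=\cF_m^{-1},\qquad H_m=\cF_m\,r^2\,\cF_m .
\end{equation}
Moreover, $\cF_m$ is the product of a fixed unitary operator and of the function
$\Xi_m(t)=2^{\i t}\,\Gamma(\frac{m+1+\i t}2)/\Gamma(\frac{m+1-\i t}2)$
of the generator of dilations.

\begin{proposition}\label{prop_hankel}
\begin{enumerate}
\item[(i)] The map $m\mapsto\cF_m$ is holomorphic, and it is bounded on each $\Pi(\beta,b)$ with $\beta>-1$.
\item[(ii)] Uniformly on each $\Pi(\beta,b)$ with $\beta>0$, the function $u=\cF_mg$ satisfies $\|u'\|+|m|\,\|r^{-1}u\|\leq c\|rg\|$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $a>0$ the function $y\mapsto\ln|\Gamma(a+\i y)|$ is even, and
\begin{equation}\label{digamma}
\big|\partial_y\ln|\Gamma(a+\i y)|\big|=\sum_{p=0}^\infty\frac{|y|}{(a+p)^2+y^2}\leq\frac1{2a}+\frac\pi2 .
\end{equation}
Hence $\ln|\Xi_m(t)|\leq|\Im(m)|\big(\frac1{\Re(m)+1}+\frac\pi2\big)$, which gives (i). For $g\in C_{\rm c}(\R_+)$, the recurrence relations for $J_m$ yield
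\[
2m\,r^{-1}u=(\cF_{m-1}+\cF_{m+1})rg,\qquad
2m\,u'=\big((m+\tfrac12)\cF_{m-1}-(m-\tfrac12)\cF_{m+1}\big)rg .
\]
So (ii) follows from (i) by density.
\end{proof}

\subsection{Gegenbauer expansions}

On $]0,\pi[$ the analog of $L_m$ is
\[
L_m^\circ:=-\partial_\theta^2+\Big(m^2-\frac14\Big)\frac1{\sin^2\theta}.
\]
Let $\Re(m)>-1$ and $\nu:=m+\frac12$. For $j=0,1,\dots$ let $\varphi_j^\nu$ be the multiple of $(\sin\theta)^\nu C_j^\nu(\cos\theta)$ with $\langle\varphi_j^\nu|\varphi_j^\nu\rangle=1$. Here $C_j^\nu$ is the Gegenbauer polynomial, replaced by the Chebyshev polynomial if $\nu=0$. The choice of sign will not matter. We have $L_m^\circ\varphi_j^\nu=(j+\nu)^2\varphi_j^\nu$, and $\langle\varphi_j^\nu|\varphi_l^\nu\rangle=0$ for $j\neq l$. The next statement is proved in Appendix \ref{app}.

\begin{proposition}\label{riesz}
The functions $\varphi_j^\nu$ form a Riesz basis of $L^2(]0,\pi[)$. More precisely, uniformly for $m$ in each $\Pi(\beta,b)$ with $\beta>-1$,
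\[
c^{-1}\sum_j|a_j|^2\leq\Big\|\sum_ja_j\varphi_j^\nu\Big\|^2\leq c\sum_j|a_j|^2 .
\]
\end{proposition}

Let $\Omega_m$ be the closed operator, diagonal in this basis, with $\Omega_m\varphi_j^\nu=(j+\nu)\varphi_j^\nu$. Its functions are defined in the same way. For example, $\|\cos(t\Omega_m)\|\leq c\,\e^{b|t|}$ on $\Pi(\beta,b)$. The projections $|\varphi_j^\nu\rangle\langle\varphi_j^\nu|$ are holomorphic in $m$. Hence so are $\cos(t\Omega_m)$ and the other functions of $\Omega_m$ used below, as locally bounded strong limits of finite sums.

\begin{proposition}\label{prop_gegen}
\begin{enumerate}
\item[(i)] Let $\Re(m)>-1$ and $0\leq t\leq\epsilon$. If $g$ vanishes for $\theta>\epsilon$, then $\cos(t\Omega_m)g$ vanishes for $\theta>2\epsilon$.
\item[(ii)] Uniformly on each $\Pi(\beta,b)$ with $\beta>0$, all $u\in\Dom(\Omega_m)$ satisfy $\|u'\|+|m|\,\|u/\sin\theta\|\leq c\|\Omega_mu\|$.
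\end{enumerate}
\end{proposition}

\begin{proof}
For real $m\geq1$, the operator $\Omega_m^2$ is the unique self-adjoint realization of $L_m^\circ$, and (i) is the usual finite speed of propagation. The general case follows by analytic continuation.

For (ii) we use the ladder relations, valid for $\Re(\nu)>\frac12$:
\begin{align*}
(\partial_\theta-\nu\cot\theta)\varphi_j^\nu&=\pm\sqrt{(j+\nu)^2-\nu^2}\;\varphi_{j-1}^{\nu+1},\\
(\partial_\theta+(\nu-1)\cot\theta)\varphi_j^\nu&=\pm\sqrt{(j+\nu)^2-(\nu-1)^2}\;\varphi_{j+1}^{\nu-1}.
\end{align*}
Both coefficients are bounded by $\sqrt2|j+\nu|$. Apply Proposition \ref{riesz} with the orders $m$ and $m\pm1$. It shows that both operators on the left, applied to a finite sum $u$, have norm at most $c\|\Omega_mu\|$. Their difference is $2m\cot\theta$, and $|\nu/m|\leq c$. So $|m|\,\|u\cot\theta\|$ and $\|u'\|$ obey the same bound. It remains to use $|m|\,\|u\|\leq c\|\Omega_mu\|$ and $1/\sin\theta\leq1+|\cot\theta|$.
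\end{proof}

\subsection{Operators as orders}

An operator $M$ on a Hilbert space $\mathcal K$ will be called \emph{admissible} if $\sigma(M)\subset\{\Re(m)>0\}$ and $M=M_0+B$, where $B$ is bounded and $M_0$ is self-adjoint and bounded from below for some equivalent scalar product.

For such $M$, fix $\Pi=\Pi(\beta,b)$ with $\beta>0$ and $b>\|B\|$ which contains $\sigma(M)$ in its interior. The resolvent of $M$ is bounded outside this interior. Let $F$ be a bounded holomorphic function on a slightly larger open half-strip, whose values are bounded operators on a Hilbert space $\mathcal G$. We set
\begin{equation}\label{calculus}
F(M):=\slim_{\epsilon\searrow0}\frac1{2\pi\i}\int_{\partial\Pi}\frac{F(m)}{(1+\epsilon m)^2}\otimes(m-M)^{-1}\,\d m .
\end{equation}

\begin{lemma}\label{lem_calc}
The limit \eqref{calculus} exists on $\mathcal G\otimes\mathcal K$, and $\|F(M)\|\leq c\sup_\Pi\|F\|$. In addition:
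\begin{enumerate}
\item[(i)] The map $F\mapsto F(M)$ is multiplicative. It sends a constant $A$ to $A\otimes\one$, and $(m-z)^{-1}$ to $\one\otimes(M-z)^{-1}$ for $z\notin\Pi$.
\item[(ii)] If $F_j$ are uniformly bounded and $F_j(m)\to F(m)$ strongly, then $F_j(M)\to F(M)$ strongly.
\item[(iii)] If $A$ is closed and $AF$ is also bounded and holomorphic, then $(A\otimes\one)F(M)=(AF)(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $F(m)=O(|m|^{-2})$, so that no regularization is needed. The vertical side of $\partial\Pi$ contributes at most $c\sup\|F\|$. On the union $\Sigma$ of the horizontal sides we put $R_0:=(m-M_0)^{-1}$ and write
\[
(m-M)^{-1}=R_0+R_0\big(B+B(m-M)^{-1}B\big)R_0 .
\]
The spectral theorem gives $\int_\Sigma\|(\one\otimes R_0)f\|^2|\d m|\leq\frac{2\pi}b\|f\|^2$, and the same for $R_0^*$. By the Schwarz inequality, the second term contributes at most $c\sup\|F\|$. The first term contributes at most
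\[
\sup_{s\in\R}\Big\|\int_\Sigma F(m)(m-s)^{-1}\d m\Big\|.
\]
Close the contour at $\Re(m)=\beta$ or at $\Re(m)=\beta+2$, whichever is farther from $s$. Cauchy's formula then bounds this quantity by $c\sup\|F\|$.

For such decaying functions, multiplicativity follows as usual from the resolvent identity on two nested contours. Let $q_\epsilon(m):=(1+\epsilon m)^{-2}$. By computing the residue outside $\Pi$ we get $q_\epsilon(M)=(\one+\epsilon M)^{-2}$, which tends strongly to $\one$. For general $F$, the operators $(q_\epsilon F)(M)$ are uniformly bounded, and
\[
(q_\epsilon F)(M)\,q_1(M)=(q_1F)(M)\,q_\epsilon(M)\to(q_1F)(M).
\]
The range of $q_1(M)$ is dense. Hence the limit exists, and $F(M)q_1(M)=(q_1F)(M)$. Now (i) follows by passing to the limit and by another residue computation. Dominated convergence on the range of $q_1(M)$ gives (ii), and the closedness of $A\otimes\one$ gives (iii).
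\end{proof}

On the range of $q_1(M)$, Fubini's theorem allows one to exchange \eqref{calculus} with Laplace transforms in a parameter. In particular, $\e^{\i tm}$ is sent to $\one\otimes\e^{\i tM}$.

\subsection{Separation of variables}\label{separation}

Let $\cA_Y\neq\emptyset$. We call $M$ a \emph{good root} of $\Lambda_Y$ if $M$ is admissible, $M^2=\Lambda_Y$, $M^\tr=M$, and $M^{-1}$ is bounded from $L^2(\Sp_Y)$ to $\cQ(\Sp_Y)$.

We treat two cases together. Let $(I,s,\tilde L_m)$ be either $(\R_+,r,L_m)$ or $(]0,\pi[,\sin\theta,L_m^\circ)$. Let $\tilde H$ be the operator of the form
\begin{gather*}
\tilde h(v,u):=\int_I\Big(\langle v'|u'\rangle+s^{-2}\big(\ell_Y(v,u)-\tfrac14\langle v|u\rangle\big)\Big),\\
\tilde\cQ:=\big\{u\in\Sob^1\big(I;L^2(\Sp_Y)\big)\mid s^{-1}u\in L^2\big(I;\cQ(\Sp_Y)\big)\big\}.
\end{gather*}
In the first case, with $Y=X$, the identification \eqref{polar} turns $(h,\cQ)$ into $(\tilde h,\tilde\cQ)$. In the second case, with $Y=\omega^\perp$, the identification \eqref{susp} does the same for the angular form on $\Sp$ in which only the interactions $a\in\cA_Y$ are kept. Both facts follow by an integration by parts. There are no boundary terms, because $\rho_Y\geq s^{-2}$ makes the functions vanishing near $s=0$ dense in the form domain.

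A holomorphic function $F$ on $\{\Re(m)>0\}$, whose values are bounded operators on $L^2(I)$, will be called \emph{regular} if
\begin{equation}\label{regular}
\|F(m)\|+\|\partial F(m)\|+|m|\,\|s^{-1}F(m)\|
\end{equation}
is bounded on each half-strip with $\beta>0$. Here $\partial$ is the derivative on $I$. The functions $\partial F$ and $s^{-1}F$ are then holomorphic as well.

\begin{lemma}\label{lem_sep}
Let $M$ be a good root of $\Lambda_Y$, and let $F$ be regular.
\begin{enumerate}
\item[(i)] $F(M)$ is bounded from $L^2$ to $\tilde\cQ$. Its norm is at most $c$ times the supremum of \eqref{regular} on $\Pi$.
\item[(ii)] If $(\tilde L_m+\lambda^2)F(m)=\one$ in the sense of distributions for all $m$, then $(\tilde H+\lambda^2)F(M)=\one$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem_calc} we have $(\partial\otimes\one)F(M)=(\partial F)(M)$ and
\[
(s^{-1}\otimes\one)F(M)=(\one\otimes M^{-1})\,(ms^{-1}F)(M).
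\]
This proves (i). For (ii) we must show that $u=F(M)f$ satisfies $\tilde h(v,u)+\lambda^2\langle v|u\rangle=\langle v|f\rangle$ for all $v\in\tilde\cQ$. By (i) and density we may assume that $f=g\otimes(\one+M)^{-2}\phi$ with $\phi\in\Dom(M^2)$. Then
\[
u=\frac1{2\pi\i}\int_{\partial\Pi}F(m)g\otimes(m-M)^{-1}\phi\,\frac{\d m}{(1+m)^2}
\]
converges absolutely in $\tilde\cQ$. Insert this into $\tilde h$ and write $\Lambda_Y=m^2+(M^2-m^2)$. The equation for $F(m)g$ may be tested against $\Sob^1_0$ functions, so we get
\[
\tilde h(v,u)+\lambda^2\langle v|u\rangle=\langle v|f\rangle
-\frac1{2\pi\i}\int_{\partial\Pi}\big\langle s^{-1}v\big|s^{-1}F(m)g\otimes(M+m)\phi\big\rangle\frac{\d m}{(1+m)^2}.
\]
The last integrand is holomorphic and $O(|m|^{-2})$ on $\Pi$. Hence the integral vanishes.
\end{proof}

\section{Wave equation on the sphere}

\subsection{Cosine functions}

We write $\widehat F(\lambda):=\int_0^\infty\e^{-\lambda t}F(t)\,\d t$. An operator $\Lambda$ on a Hilbert space \emph{has a cosine function} $C$ if $C$ is strongly continuous on $[0,\infty[$, $C(0)=\one$, $\|C(t)\|\leq c\,\e^{ct}$, and
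\[
\widehat C(\lambda)=\lambda(\Lambda+\lambda^2)^{-1}\quad\hbox{for all large }\lambda>0.
\]
This expresses the well-posedness of $u''+\Lambda u=0$. We set $E(t):=\int_0^tC(s)\,\d s$. Then, see \cite[Sec.~3.14]{ABHN},
\begin{equation}\label{mild}
\Lambda\int_0^tE(s)f\,\d s=f-C(t)f\quad\hbox{for all }f.
\end{equation}

\begin{lemma}\label{lem_root}
Suppose that $\Lambda$ has a cosine function and that $\sigma(\Lambda)$ does not meet $]-\infty,0]$. Then $M:=\Lambda^{1/2}$ is admissible, and $E(t)=M^{-1}\sin(tM)$.
\end{lemma}

\begin{proof}
We have $\|(\Lambda+\lambda^2)^{-1}\|\leq c(1+\lambda^2)^{-1}$ for $\lambda\geq0$. So the square root is defined by $M^{-1}=\frac2\pi\int_0^\infty(\Lambda+\lambda^2)^{-1}\d\lambda$. Its spectrum lies in $\{\Re(m)>0\}$, and $\|(M+s)^{-1}\|\leq c/s$ for $s>0$. Fattorini's theorem \cite[Thm.~3.16.7]{ABHN} states that, on a Hilbert space, the square root of such an operator with a cosine function generates a $C_0$-group $\e^{\i tM}$. The formula for $E$ follows by comparing Laplace transforms.

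Following \cite{Ha}, take $\kappa$ larger than the growth rate of the group, and introduce the equivalent scalar product
\[
(f|g)_1:=\int_\R(\e^{\i tM}f|\e^{\i tM}g)\,\e^{-2\kappa|t|}\,\d t .
\]
Then $\|\e^{\i tM}\|_1\leq\e^{\kappa|t|}$, and hence $|\Im(f|Mf)_1|\leq\kappa\|f\|_1^2$. Thus $M=M_0+B$ with $B$ bounded and $M_0$ Hermitian. Since $\i M_0$ generates a group, $M_0$ is self-adjoint. It is bounded from below, because $M_0+s=M+s-B$ is invertible for all large $s$.
\end{proof}

\subsection{Local models}

Let $\Lambda$ be an operator on $L^2(\Sp)$ and $\omega\in\Sp$. A \emph{local model} of $\Lambda$ at $\omega$ is an operator $\Lambda_\omega$ on $L^2(\Sp)$ with a cosine function $C_\omega$, together with a radius $\epsilon>0$ and a bounded operator $B_\omega$, such that:
\begin{enumerate}
\item[(a)] if $f$ vanishes outside $O(\omega,\epsilon)$ and $t\leq\epsilon$, then $C_\omega(t)f$ vanishes outside $O(\omega,2\epsilon)$;
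\item[(b)] if $u\in\Dom(\Lambda_\omega)$ vanishes outside $O(\omega,2\epsilon)$, then $u\in\Dom(\Lambda)$ and $\Lambda u=\Lambda_\omega u+B_\omega u$.
\end{enumerate}

\begin{lemma}\label{lem_glue}
Suppose that $\Lambda$ has a local model at every point. Then $\Lambda+\lambda^2$ is onto for large $\lambda$. If it is also injective for large $\lambda$, then $\Lambda$ has a cosine function. The constant in $\|C(t)\|\leq c\,\e^{ct}$ depends only on a finite cover by the caps $O(\omega,\epsilon)$, and on bounds for the corresponding $\|B_\omega\|$ and $\sup_{t\leq\epsilon}\|C_\omega(t)\|$.
\end{lemma}

\begin{proof}
Choose a finite measurable partition of $\Sp$ into sets $U_j\subset O(\omega_j,\epsilon_j)$. Choose $\chi_j\in C_{\rm c}^\infty([0,\epsilon_j[)$ equal to $1$ near $0$. Labeling the models by $j$, we set
\begin{align*}
E_0(t)&:=\sum_j\chi_j(t)E_j(t)\one_{U_j},\\
K(t)&:=\sum_j\big(\chi_j''(t)E_j(t)+2\chi_j'(t)C_j(t)+\chi_j(t)B_jE_j(t)\big)\one_{U_j}.
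\end{align*}
By \eqref{mild} and integrations by parts, $\widehat{\chi_jE_j}(\lambda)$ maps into $\Dom(\Lambda_j)$, and
\[
(\Lambda_j+\lambda^2)\widehat{\chi_jE_j}=\one+\widehat{\chi_j''E_j}+2\widehat{\chi_j'C_j}.
\]
By (a) we may apply (b) to $\widehat{\chi_jE_j}(\lambda)\one_{U_j}f$. Summing over $j$ we get $(\Lambda+\lambda^2)\widehat E_0=\one+\widehat K$.

The function $K$ is strongly continuous, and $\kappa:=\sup\|K(t)\|$ is finite. Therefore the series of convolution powers $Z:=\sum_{p\geq1}(-K)^{*p}$ converges, and $\|Z(t)\|\leq\kappa\,\e^{\kappa t}$. Put
\begin{equation}\label{glued}
E:=E_0+E_0*Z,\qquad C:=E'=E_0'+E_0'*Z .
\end{equation}
For $\lambda>\kappa$ we obtain $(\Lambda+\lambda^2)\widehat E=(\one+\widehat K)(\one+\widehat Z)=\one$. Since $\widehat C=\lambda\widehat E$ and $C(0)=\one$, all the statements follow.
\end{proof}

\subsection{Induction on the dimension}

\begin{theorem}\label{thm_root}
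If $V$ is not collapsing, then $\Lambda_Y$ has a good root for every subspace $Y$ with $\cA_Y\neq\emptyset$.
\end{theorem}

\begin{proof}
If $\dim Y=1$, then $Y$ is a cluster subspace. So $\Lambda_Y$ is a diagonal $2\times2$ matrix with no eigenvalue in $]-\infty,0]$, and the claim is clear. Let $\dim Y\geq2$, and assume the claim in lower dimensions.

We first construct a local model at $\omega\in\Sp_Y$. Set $Y':=Y\cap\omega^\perp$. Define $\Lambda_\omega$ and its form domain $\cQ_\omega$ like $\Lambda_Y$ and $\cQ(\Sp_Y)$, but keeping only the interactions $a\in\cA_{Y'}$. The other $a\in\cA_Y$ satisfy $\omega^a\neq0$. Hence $\rho_Y-\rho_{Y'}$ is bounded on $O(\omega,2\epsilon)$ for small $\epsilon$. Since $\cQ(\Sp_Y)\subset\cQ_\omega$, condition (b) holds with $B_\omega=(V_Y-V_{Y'})\one_{O(\omega,2\epsilon)}$.

We claim that $\Lambda_\omega$ has a cosine function satisfying (a), and that
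\begin{equation}\label{energy}
E_\omega(t):L^2\to\cQ_\omega\ \hbox{ is bounded, locally uniformly in }t.
\end{equation}
If $\cA_{Y'}=\emptyset$, these are standard facts about the free wave equation on the sphere. Otherwise $\Lambda_{Y'}$ has a good root $M'$, and $\Lambda_\omega$ is the operator $\tilde H$ of Section \ref{separation} built from $\ell_{Y'}$ on $]0,\pi[$. For $\lambda\geq0$ and $\Re(z)>\frac12$ we have $|z/(z^2+\lambda^2)|\leq2$. So by Propositions \ref{riesz} and \ref{prop_gegen}(ii), the function $G_\lambda(m):=(\Omega_m^2+\lambda^2)^{-1}$ is regular. Lemma \ref{lem_sep}(ii) and the symmetry of $\Lambda_\omega$ give
\begin{equation}\label{modelres}
(\Lambda_\omega+\lambda^2)^{-1}=G_\lambda(M')\quad\hbox{for all }\lambda\geq0 .
\end{equation}
Define $C_\omega(t)$ by substituting $M'$ into $m\mapsto\cos(t\Omega_m)$. By Lemma \ref{lem_calc} it is strongly continuous and exponentially bounded, and its Laplace transform is $\lambda G_\lambda(M')$. Condition (a) follows from Proposition \ref{prop_gegen}(i) and multiplicativity. Finally, \eqref{energy} follows from Lemma \ref{lem_sep}(i), applied to the regular function $\Omega_m^{-1}\sin(t\Omega_m)$. The claim is proved.

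Since $\Lambda_Y$ is symmetric, Lemma \ref{lem_glue} shows that it has a cosine function. The norms of $\cQ_\omega$ and $\cQ(\Sp_Y)$ are equivalent on functions vanishing outside $O(\omega,2\epsilon)$. Therefore \eqref{energy} and \eqref{glued} show that $E_0(t)$ and $E(t)$ are bounded from $L^2$ to $\cQ(\Sp_Y)$, locally uniformly in $t$. In particular, the resolvent $\widehat E_0(\one+\widehat Z)$ maps into $\Sob^1(\Sp_Y)$, and so it is compact.

Next we check that $\sigma(\Lambda_Y)$ does not meet $]-\infty,0]$. If $Y$ is a cluster subspace, this is our assumption, because the spectrum consists of eigenvalues. If not, some $\omega\in\Sp_Y$ is orthogonal to all $X^a\subset Y$. Then $\Lambda_Y=\Lambda_\omega$, and \eqref{modelres} applies.

By Lemma \ref{lem_root}, $M=\Lambda_Y^{1/2}$ is admissible. The integral formula for $M^{-1}$ gives $M^\tr=M$. It remains to note the identity
\[
M^{-1}=2\int_0^1E(t)\sin(tM)\,\d t+\frac12E(2)M^{-1},
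\]
which comes from $2\sin^2(tM)=\one-\cos(2tM)$. It shows that $M^{-1}$ is bounded from $L^2$ to $\cQ(\Sp_Y)$.
\end{proof}

\section{Diagonalization and scattering}

In this section $V$ is not collapsing, and $M$ is the good root of $\Lambda=\Lambda_X$. The next two theorems together prove Theorem \ref{main}(ii).

\subsection{Generalized Hankel transformation}

Let $\cF$ be the operator obtained by substituting $M$ into $m\mapsto\cF_m$. By \eqref{polar} it acts on $L^2(X)$.

\begin{theorem}\label{thm_diag}
The operator $\cF$ is bounded and $\cF=\cF^\tr=\cF^{-1}$. Moreover,
\[
H=\cF\,|x|^2\,\cF,\qquad \cQ=\cF\,\Dom(|x|).
\]
\end{theorem}

\begin{proof}
The first sentence follows from \eqref{hankel}, Proposition \ref{prop_hankel}(i) and Lemma \ref{lem_calc}. By Proposition \ref{prop_hankel}(ii), the functions $\cF_m(1+r^2)^{-1/2}$ and $(H_m+1)^{-1}=\cF_m(1+r^2)^{-1}\cF_m$ are regular. Hence Lemma \ref{lem_sep} shows that $\cF$ is bounded from $\Dom(|x|)$ to $\cQ$, and that
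\[
(H+1)\,\cF(1+|x|^2)^{-1}\cF=\one .
\]
Being symmetric and onto, $H+1$ is injective. This gives the formula for $H$. Finally, for $u\in\cQ$ and $g\in\Dom(|x|^2)$,
\[
\big|\big\langle\cF u\,\big|\,|x|^2g\big\rangle\big|=|h(u,\cF g)|\leq c\|u\|_\cQ\|(1+|x|)g\| .
\]
Therefore $\cF u\in\Dom(|x|)$.
\end{proof}

\subsection{M{\o}ller operators and scattering operator}\label{scatt}

Let $\Phi$ be the unitary Fourier transformation on $L^2(X)$, and let $(\mathsf Pf)(x):=f(-x)$.

\begin{theorem}\label{thm_scatt}
The M{\o}ller operators exist and are given by
\[
W^\pm=\cF\,\e^{\pm\i\frac\pi2(M+1-\frac n2)}\,\Phi^{\pm1}.
\]
The scattering operator $S:=(W^+)^{-1}W^-$ satisfies
$\Phi S\Phi^{-1}=\e^{-\i\pi(M+1-\frac n2)}\,\mathsf P$.
\end{theorem}

\begin{proof}
Let $N_t$ be the multiplication by $\e^{\i r^2/4t}$, and let $U_t$ be the unitary dilation by the factor $2|t|$. For $\pm t>0$ we have
\begin{equation}\label{weber}
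\e^{-\i tH_m}=\e^{\mp\i\frac\pi2(m+1)}N_tU_t\cF_mN_t,\qquad
\e^{\i t\Delta}=\e^{\mp\i\frac\pi4n}N_tU_t\Phi^{\pm1}N_t .
\end{equation}
For real $m$, the first identity is Weber's formula $\frac{\sqrt{rr'}}{2t}\e^{-(r^2+r'^2)/4t}I_m(\frac{rr'}{2t})$ for the kernel of $\e^{-tH_m}$, see \cite[Sec.~13.31]{W}, taken at imaginary time. Both of its sides are holomorphic in $m$, so it holds for $\Re(m)>-1$. Substituting $M$ for $m$ and inverting, we obtain
\[
\e^{\i tH}\e^{\i t\Delta}=N_t^{-1}\,\cF\,\e^{\pm\i\frac\pi2(M+1-\frac n2)}\,\Phi^{\pm1}N_t .
\]
Since $N_t^{\pm1}\to\one$ strongly, the formula for $W^\pm$ follows. The formula for $S$ follows from $\cF^2=\one$ and $\Phi^{-2}=\mathsf P$.
\end{proof}

\section{Calogero--Moser operators}

We now apply the same method to operators which, in general, are not defined by the form $h$.

\subsection{The holomorphic family}

Let $R\subset X$ be a root system made of unit vectors. It need not be crystallographic or span $X$, and it may be empty. Let $R_+$ be a positive subsystem, and let $s_\alpha$ be the reflection in $\alpha^\perp$, acting on functions. A \emph{multiplicity} is a function $k:R\to\C$ invariant under all $s_\alpha$. We set
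\[
\delta_k(x):=\prod_{\alpha\in R_+}|\alpha\cdot x|^{k_\alpha},\qquad
\gamma:=\sum_{\alpha\in R_+}k_\alpha,\qquad
\cT:=\{k\mid\delta_k\in L^2_{\rm loc}(X)\}.
\]
Polar coordinates and an induction on the rank show that $k\in\cT$ if and only if
\begin{equation}\label{tube}
\Re\big(m_Y(k)\big)>-1,\qquad m_Y(k):=\sum_{\alpha\in R_+\cap Y}k_\alpha+\frac{\dim Y}2-1,
\end{equation}
for all nonzero subspaces $Y$ spanned by roots. Thus $\cT$ is open and convex, and it contains all $k$ with $\Re(k)\geq0$. For $R=A_{N-1}$ it is the half-plane $\Re(k)>-1/N$.

We recall some standard facts, see \cite{Ro,dJ2}. The Dunkl Laplacian
\[
\Delta_k:=\Delta+\sum_{\alpha\in R_+}k_\alpha\Big(\frac{2\partial_\alpha}{\alpha\cdot x}-\frac{1-s_\alpha}{(\alpha\cdot x)^2}\Big)
\]
preserves smooth functions, the polynomials $\cP$ and the Schwartz space $\cS$. Away from the mirrors,
\begin{equation}\label{CMexpr}
-\delta_k\Delta_k\delta_k^{-1}=-\Delta+\sum_{\alpha\in R_+}\frac{k_\alpha(k_\alpha-s_\alpha)}{(\alpha\cdot x)^2}.
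\end{equation}
On invariant functions this is the usual Calogero--Moser Hamiltonian. The operator \eqref{CMexpr} is symmetric on $\delta_k\cS$ for $k\geq0$, and hence for all $k\in\cT$ by analytic continuation. We denote its closure in $L^2(X)$ by $H(k)$.

Let $\cH_l$ be the space of homogeneous polynomials of degree $l$ annihilated by $\Delta_k$, and let $\psi:=\e^{-|x|^2/2}$. For $\Re(k)\geq0$, the Dunkl transformation $D_k$ is continuous on $\cS$ and satisfies
\begin{equation}\label{dunkl}
D_k(p\psi)=(-\i)^lp\psi\quad(p\in\cH_l),\qquad D_k|x|^2=-\Delta_kD_k,
\end{equation}
see \cite[Thm.~2.2 and Cor.~3.2]{dJ2}.

\begin{theorem}\label{CM}
\begin{enumerate}
\item[(i)] There is a holomorphic family of bounded involutions $\cF(k)$, $k\in\cT$, such that $H(k)=\cF(k)\,|x|^2\,\cF(k)$. In particular, $H(k)$ is a holomorphic family of closed operators similar to $-\Delta$.
\item[(ii)] For $k\in\cT$, the M{\o}ller operators for the pair $(H(k),-\Delta)$ exist and are bounded and invertible. The scattering operator is $\e^{-\i\pi\gamma}\one$.
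\item[(iii)] For $\Re(k)\geq0$, $D_k$ extends to a bounded invertible operator on $L^2(X,|\delta_k|^2\d x)$. The operators $\delta_kD_k\delta_k^{-1}$ continue to a holomorphic family of bounded invertible operators on $L^2(X)$ for $k\in\cT$.
\end{enumerate}
\end{theorem}

The proof rests on an estimate for expansions in the spaces $\cH_l$.

\subsection{Spherical harmonics}\label{harmonics}

Set $m_l:=l+\gamma+\frac n2-1$. For $k\in\cT$ we have $\Re(m_0)>-1$. For $p\in\cH_l$ one computes
\[
\Delta_k(|x|^{2j}p)=4j(j+m_l)|x|^{2j-2}p .
\]
By induction on the degree, this gives $\cP=\bigoplus_{j,l}|x|^{2j}\cH_l$ whenever $m_0\notin\{-1,-2,\dots\}$. The components depend holomorphically on such $k$.

Let $k\in\cT$. The angular part of \eqref{CMexpr} is
\[
\Lambda^0:=-\Delta_\Sp+\frac{(n-2)^2}4+\sum_{\alpha\in R_+}\frac{k_\alpha(k_\alpha-s_\alpha)}{(\alpha\cdot x)^2},\qquad
\Dom(\Lambda^0):=\delta_kC^\infty(\Sp).
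\]
It is symmetric, and it equals $m_l^2$ on $\mathcal E_l:=\delta_k\cH_l|_\Sp$. These spaces together span $\delta_k\cP|_\Sp$, which is dense in $L^2(\Sp)$. They are mutually orthogonal for $\langle\cdot|\cdot\rangle$. Indeed, $m_l^2=m_j^2$ with $l\neq j$ forces $\{l,j\}=\{0,1\}$, and then one uses parity. It follows that $\langle\cdot|\cdot\rangle$ is nondegenerate on each $\mathcal E_l$. So there is a projection $P_l=P_l^\tr$ onto $\mathcal E_l$, given by the inverse of a Gram matrix. It depends holomorphically on $k$.

Let $\Lambda:=(\Lambda^0)^\tr$. This is a closed extension of $\Lambda^0$. For $\lambda>|\Im(\gamma)|$ the operator $\Lambda^0+\lambda^2$ has a dense range, so that $\Lambda+\lambda^2$ is injective.

\begin{proposition}\label{prop_harm}
Locally uniformly in $k\in\cT$,
\[
c^{-1}\|f\|^2\leq\sum_l\|P_lf\|^2\leq c\|f\|^2,\qquad f\in L^2(\Sp).
\]
\end{proposition}

\begin{proof}
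We use induction on $n$. All constants will be locally uniform in $k$. For $n=1$, the operators $P_0$ and $P_1$ project onto even and odd functions, and the claim is obvious.

Let $n\geq2$ and $\omega\in\Sp$. Then $R':=R\cap\omega^\perp$ is a root system in $\omega^\perp$, and the restriction of $k$ satisfies \eqref{tube}. We mark the corresponding objects by a prime. Let $\Lambda_\omega$ be the operator on $L^2(\Sp)$ defined like $\Lambda$, with $R'$ in place of $R$. Using \eqref{susp}, set
\[
C_\omega(t):=\sum_l\cos(t\Omega_{m_l'})\otimes P_l' .
\]
All $m_l'$ lie in one half-strip with $\beta>-1$. By the induction hypothesis and Proposition \ref{riesz}, $C_\omega$ is strongly continuous and $\|C_\omega(t)\|\leq c\,\e^{ct}$. For $p\in\cH_l'$ and $\nu=m_l'+\frac12$, the function $\varphi_j^\nu\otimes\delta_k'p$ is the product of $\delta_k'$ and a polynomial on $\Sp$. It is an eigenfunction of $\Lambda_\omega$ with the eigenvalue $(j+\nu)^2$. These functions span a dense subspace, and $\Lambda_\omega+\lambda^2$ is closed and injective for large $\lambda$. Hence $C_\omega$ is the cosine function of $\Lambda_\omega$. It satisfies (a) by Proposition \ref{prop_gegen}(i).

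Choose $\epsilon$, independently of $k$, so that the closure of $O(\omega,3\epsilon)$ meets no mirror of $R\setminus R'$. The caps around $\omega$ are invariant under $s_\alpha$ for $\alpha\in R'$, and $\delta_k/\delta_k'$ is smooth and nonzero on $O(\omega,3\epsilon)$. Let $u\in\Dom(\Lambda_\omega)$ vanish outside $O(\omega,2\epsilon)$. Then so does $\Lambda_\omega u$. On $O(\omega,3\epsilon)$, every element of $\delta_kC^\infty(\Sp)$ agrees with an element of $\delta_k'C^\infty(\Sp)$. Testing against it, we obtain (b) with
\[
B_\omega=\sum_{\alpha\in R_+\setminus R'}\frac{k_\alpha(k_\alpha-s_\alpha)}{(\alpha\cdot x)^2}\,\one_{O(\omega,2\epsilon)} .
\]
By Lemma \ref{lem_glue}, $\Lambda$ has a cosine function with $\|C(t)\|\leq c\,\e^{ct}$.

Let now $f=\sum f_l$ be a finite sum with $f_l\in\mathcal E_l$. Then $C(t)f=\sum\cos(tm_l)f_l$. Choose $\eta\in C_{\rm c}^\infty(\R_+)$ with $\sum_{p\in\Z}\eta(t+2\pi p)=\frac1{2\pi}$, and put $\tilde\eta(z):=\int\eta(t)\e^{-\i tz}\d t$. Thus $\tilde\eta(0)=1$, and $\tilde\eta$ vanishes at all other integers. We have
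\[
g_l:=2\int\eta(t)\e^{-\i tm_l}C(t)f\,\d t=f_l+\sum_{j\geq0}\tilde\eta(l+j+2m_0)f_j .
\]
Parseval's identity for Fourier series gives $\sum\|g_l\|^2\leq c\|f\|^2$. Since $\tilde\eta$ decays rapidly on horizontal strips, there is $l_0$ such that
$\sum_{l\geq l_0}\sum_{j\geq0}|\tilde\eta(l+j+2m_0)|^2\leq\frac14$. For $l<l_0$ we use $\|f_l\|\leq\|P_l\|\,\|f\|$. Altogether,
\[
\Big(\sum\|f_l\|^2\Big)^{1/2}\leq c\|f\|+\frac12\Big(\sum\|f_l\|^2\Big)^{1/2}.
\]
This proves the upper bound, which extends to all $f$ by density. The lower bound follows from the upper one and from $\langle f|g\rangle=\sum\langle P_lf|P_lg\rangle$.
\end{proof}

\subsection{Dunkl transformation and scattering}

\begin{proof}[Proof of Theorem \ref{CM}]
By Propositions \ref{prop_hankel}(i) and \ref{prop_harm}, the series
\[
\cF(k):=\sum_l\cF_{m_l}\otimes P_l,\qquad
\tilde D(k):=\sum_l(-\i)^l\cF_{m_l}\otimes P_l
\]
converge strongly, with partial sums bounded locally uniformly in $k$. Hence both sums are holomorphic on $\cT$, and $\cF(k)^2=\tilde D(k)^4=\one$.

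Let $A:=\cF(k)|x|^2\cF(k)=\bigoplus_lH_{m_l}$. The space $\delta_k\cP\psi$ is spanned by the vectors
\[
r^{m_l+\frac12+2j}\e^{-r^2/2}\otimes\phi,\qquad\phi\in\mathcal E_l .
\]
Their radial factors belong to $\Dom(H_{m_l})$, so $A$ coincides with \eqref{CMexpr} on $\delta_k\cP\psi$. For $j=0$ the radial factor is fixed by $\cF_{m_l}$. Together with $\cF(k)|x|^2=A\cF(k)$, this shows that $\cF(k)$ maps $\delta_k\cP\psi$ onto itself. Since $\cP\psi$ is dense in $\cS$, the space $\delta_k\cP\psi$ is a core for $H(k)$ and for $|x|^2$. It is therefore a core for $A$ as well. Thus $A=H(k)$, which proves (i).

We can now apply \eqref{weber} to each $H_{m_l}$ and repeat the proof of Theorem \ref{thm_scatt}, with $M=\sum m_lP_l$. Since $\sum(-1)^lP_l=\mathsf P$, we get $S=\e^{-\i\pi\gamma}\one$. This is (ii).

Finally, $\delta_k^{-1}\tilde D(k)\delta_k$ satisfies \eqref{dunkl} on $\cP\psi$. For $\Re(k)\geq0$ it therefore agrees with $D_k$ on $\cP\psi$, and by continuity on $\cS$. This gives (iii).
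\end{proof}

\section{The maximal region of parameters}

The \emph{gap} ${\rm gap}(A,A')$ between two closed operators is the norm of the difference of the orthogonal projections onto their graphs. A holomorphic family of closed operators is continuous for the gap, even if the resolvent sets are empty \cite[Sec.~VII.1.2]{K2}.

\begin{theorem}\label{boundary}
\begin{enumerate}
\item[(i)] Let $\Re(m_*)=-1$. Then $H_m$ has no limit for the gap as $m\to m_*$ with $\Re(m)>-1$.
\item[(ii)] Let $U$ be an open set which meets $\partial\cT$. No gap-continuous family of closed operators on $U$ coincides with $H(k)$ on $U\cap\cT$.
\end{enumerate}
In particular, neither family has a holomorphic continuation across any boundary point.
\end{theorem}

\begin{proof}
Let $A$ be symmetric, $f\in\Dom(A)$ and $g\in\Dom(A')$. Projecting $(g,A'g)$ onto the graph of $A$ we obtain
\begin{equation}\label{gap}
\big|\langle Af|g\rangle-\langle f|A'g\rangle\big|\leq{\rm gap}(A,A')\,\big(\|f\|+\|Af\|\big)\big(\|g\|+\|A'g\|\big).
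\end{equation}

(i) Let $m_*=-1+\i\tau$, $m:=m_*+\epsilon$ and $m':=m_*+2\epsilon$. Take $\chi\in C_{\rm c}^\infty([0,\infty[)$ equal to $1$ near $0$, and set
\[
f_\epsilon:=r^{\frac12+m}\chi\in\Dom(H_m),\qquad
g_\epsilon:=r^{\frac32-\i\tau}(r^\epsilon-r^{2\epsilon})\chi\in\Sob_0^2(\R_+).
\]
By Rellich's inequality, $L_{m'}$ is bounded from $\Sob_0^2(\R_+)$ to $L^2$, so that $g_\epsilon\in\Dom(H_{m'})$. We have $L_{m'}r^{1/2+\sigma}=(m'^2-\sigma^2)r^{\sigma-3/2}$. For both exponents $\sigma=-m_*+\epsilon$ and $\sigma=-m_*+2\epsilon$ which occur in $g_\epsilon$, the coefficient is $O(\epsilon)$. Consequently, as $\epsilon\searrow0$,
\begin{equation}\label{sizes}
\begin{aligned}
\|f_\epsilon\|&=O(\epsilon^{-1/2}),&\qquad\|L_mf_\epsilon\|&=O(1),\\
\|g_\epsilon\|&=O(\epsilon),&\|L_{m'}g_\epsilon\|&=O(\epsilon^{1/2}).
\end{aligned}
\end{equation}
On the other hand, an integration by parts gives
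\begin{equation}\label{pairing}
\langle L_mf_\epsilon|g_\epsilon\rangle-\langle f_\epsilon|L_{m'}g_\epsilon\rangle
=(m^2-m'^2)\int_0^\infty(r^{2\epsilon}-r^{3\epsilon})\chi^2\,\frac{\d r}r\ \longrightarrow\ \frac{1-\i\tau}3 .
\end{equation}
By \eqref{gap}, ${\rm gap}(H_m,H_{m'})\geq c$ for all small $\epsilon$. This proves (i).

(ii) Let $k_*\in U\cap\partial\cT$. Among the subspaces spanned by roots, choose a minimal $Y$ with $\Re(m_Y(k_*))=-1$. After a small imaginary shift of $k_*$ we may assume that $m_*:=m_Y(k_*)$ is not real. Let $\phi_k$ be the restriction of $\prod_{\alpha\in R_+\cap Y}|\alpha\cdot x|^{k_\alpha}$ to $\Sp_Y$. By the minimality of $Y$, it belongs to $L^2(\Sp_Y)$ and is continuous in $k$ near $k_*$.

Since $m_*$ is not real, the decomposition of Section \ref{harmonics} for $R\cap Y$ remains valid at $k_*$. By continuity from $\cT$, the function $\phi_{k_*}$ is orthogonal to $\phi_{k_*}\cH_l$ for all $l\geq1$. It cannot be orthogonal to a dense subspace. Hence $\langle\phi_{k_*}|\phi_{k_*}\rangle\neq0$.

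Adding positive constants to $k_*$, we obtain $k,k'\in\cT$ with $m_Y(k)=m$ and $m_Y(k')=m'$, where $m,m'$ are as in (i). Choose a real $\zeta\in C_{\rm c}^\infty(Y^\perp)$ of norm $1$, supported away from the mirrors of $R\setminus Y$. On $Y\oplus Y^\perp$ set
\[
f:=f_\epsilon\otimes\phi_k\otimes\zeta,\qquad g:=g_\epsilon\otimes\phi_{k'}\otimes\zeta .
\]
If the support of $\chi$ is small, the supports of $f$ and $g$ avoid these mirrors too. Then $f\in\delta_kC_{\rm c}^\infty(X)$. Approximating $g_\epsilon$ in $\Sob_0^2$ by elements of $C_{\rm c}^\infty(\R_+)$, we see that $g\in\Dom(H(k'))$. The Laplacian on $Y^\perp$ and the roots outside $Y$ give bounded contributions:
\begin{align*}
H(k)f&=L_mf_\epsilon\otimes\phi_k\otimes\zeta+O(\|f_\epsilon\|),\\
H(k')g&=L_{m'}g_\epsilon\otimes\phi_{k'}\otimes\zeta+O(\|g_\epsilon\|).
\end{align*}
By \eqref{sizes}, the product of the graph norms in \eqref{gap} stays bounded, and the remainders change the left-hand side by $O(\epsilon^{1/2})$. By \eqref{pairing}, the left-hand side has a nonzero limit. Thus ${\rm gap}(H(k),H(k'))\geq c$, although both $k$ and $k'$ tend to $k_*$.
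\end{proof}

\appendix

\section{Gegenbauer functions of complex order}\label{app}

Here we prove Proposition \ref{riesz}. Write $\nu=\mu+\i y$, where $\mu\geq\mu_0:=\beta+\frac12>-\frac12$ and $|y|\leq b$. All constants depend only on $\beta$ and $b$.

It is enough to prove the upper bound. Indeed, the $\varphi_j^\nu$ span a dense subspace, and the lower bound follows from the upper one by pairing $\sum a_j\varphi_j^\nu$ with $\sum\bar a_j\varphi_j^\nu$.

\subsection{The connection matrix}

Set $p_j^\nu:=\Gamma(\nu)C_j^\nu$, which is regular at $\nu=0$ if $j\geq1$. We use two classical identities \cite[Secs.~6.4 and 7.1]{AAR}, which extend to complex $\nu$ by analyticity. The first one is
\[
\int_0^\pi p_j^\nu(\cos\theta)^2(\sin\theta)^{2\nu}\d\theta=h_j(\nu):=\frac{\pi2^{1-2\nu}\,\Gamma(j+2\nu)}{j!\,(j+\nu)} .
\]
The second one is Gegenbauer's connection formula
\begin{equation}\label{connection}
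p_j^\nu=\sum_{l=0}^jt_{j-l}\,\frac{\Gamma(\nu+\frac{j+l}2)}{\Gamma(\mu+1+\frac{j+l}2)}\,(l+\mu)\,p_l^\mu,
\qquad\sum_{q\geq0}t_qz^q:=(1-z^2)^{-\i y}.
\end{equation}
Only even $j-l$ occur in this sum. We put $t_q:=0$ for $q<0$.

The functions $\varphi_l^\mu$ form an orthonormal basis, and $|(\sin\theta)^{\i y}|=1$. So we need to bound on $\ell^2$ the matrix $T$ defined by
$(\sin\theta)^{-\i y}\varphi_j^\nu=\sum_lT_{lj}\varphi_l^\mu$.
For the moment, let $j,l\geq0$ if $\mu\geq\frac12$, and $j,l\geq1$ if $\mu<\frac12$. Then \eqref{connection} gives
\[
T_{lj}=A_{lj}\sqrt{\frac{d_l}{d_j}}\,\sqrt{\frac{h_j(\mu)}{h_j(\nu)}},\qquad
A_{lj}:=t_{j-l}\,G_{lj},\qquad d_j:=\frac{\Gamma(j+2\mu)}{j!},
\]
where, by the Beta integral,
\begin{align}
G_{lj}&:=\sqrt{(l+\mu)(j+\mu)}\,\frac{\Gamma(\nu+\frac{j+l}2)}{\Gamma(\mu+1+\frac{j+l}2)}\nonumber\\
&=\frac1{\Gamma(1-\i y)}\int_0^1e_l(x)e_j(x)\Big(\frac x{1-x}\Big)^{\i y}\frac{\d x}x,
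\qquad e_j(x):=\sqrt{j+\mu}\;x^{\frac{j+\mu}2}.\label{beta}
\end{align}
By \eqref{digamma} we have $|h_j(\mu)/h_j(\nu)|\leq c$, so this diagonal factor can be ignored.

Recall that multiplying the entries of a matrix by $(u_l|v_j)$, where $u_l,v_j$ are unit vectors in a Hilbert space, does not increase its norm. The Toeplitz matrix $(t_{j-l})$ has norm at most $\sup_{|z|<1}|(1-z^2)^{-\i y}|\leq\e^{\pi b/2}$. The $e_j$ are unit vectors in $L^2(]0,1[,\d x/x)$. Hence \eqref{beta} gives
\[
\|A\|\leq\e^{\pi b/2}\,|\Gamma(1-\i y)|^{-1}\leq c .
\]

\subsection{The case $\mu\geq\frac12$}

In this case $d_{j+1}/d_j=(j+2\mu)/(j+1)\geq1$. The functions $u_j:=d_j^{-1/2}\one_{[0,d_j]}$ are unit vectors in $L^2(\R_+)$, and $(u_l|u_j)=\sqrt{d_l/d_j}$ for $l\leq j$. Since $A_{lj}=0$ for $l>j$, we obtain $\|T\|\leq c\|A\|\leq c$.

\subsection{The case $\mu<\frac12$}

Let $1\leq l\leq j$. From $|t_{2q}|=\frac{|y|}q\prod_{p=1}^{q-1}(1+y^2/p^2)^{1/2}$ and from \eqref{beta} we get
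\[
|t_{j-l}|\leq\frac c{j-l+1},\qquad|G_{lj}|\leq c\Big(\frac lj\Big)^{1/2}.
\]
Moreover, $d_l/d_j=\prod_{p=l}^{j-1}\big(1+\frac{1-2\mu}{p+2\mu}\big)$. This product is at most $c(j/l)^{1-2\mu}$, and for $l\geq j/2$ it is at most $1+c(j-l)/j$. Therefore
\[
0\leq\sqrt{\frac{d_l}{d_j}}-1\leq c\,\frac{j-l}j\Big(\frac jl\Big)^{\frac12-\mu},
\qquad
\Big|A_{lj}\sqrt{\frac{d_l}{d_j}}-A_{lj}\Big|\leq\frac cj\Big(\frac lj\Big)^{\mu_0}.
\]
Since $\mu_0>-\frac12$, the triangular matrix on the right is bounded, by the Schur test with the weight $j^{-1/2}$. So the part of $T$ with $j,l\geq1$ is bounded.

It remains to consider the row $l=0$. The entry $T_{00}$ is bounded, because $\nu$ stays in a compact set on which
$\int_0^\pi(\sin\theta)^{2\nu}\d\theta=\sqrt\pi\,\Gamma(\nu+\frac12)/\Gamma(\nu+1)$
is finite and nonzero. For odd $j$ we have $T_{0j}=0$. For even $j\geq2$ we use $\mu p_0^\mu=\Gamma(\mu+1)$ in \eqref{connection}. Stirling's formula gives
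\[
|T_{0j}|\leq c\,j^{-2}|h_j(\nu)|^{-1/2}\leq c\,j^{-1-\mu_0},
\]
which is square summable. This completes the proof of Proposition \ref{riesz}. \qed

\end{document}
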